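\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lf}{\mathfrak{L}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{center}
{\bf\Large Irreducible Fermi Surfaces and Absence of Embedded\\[0.7ex] Defect States for Three-Dimensional Photonic Crystals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2ex}
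\centerline{\parbox{0.9\textwidth}{
{\bf Abstract.}\
This work proves that the Fermi surface of the Maxwell system in a smooth, isotropic, triply periodic dielectric is irreducible at every nonzero frequency, provided that the refractive index is not a finite sum of layered profiles. The contrast is arbitrary. It follows that a local defect in such a crystal cannot bind a state at a frequency inside a spectral band. The same results hold for a class of magnetic media and for continuous bilayer Schr\"odinger operators. The Fermi surface of each of these systems has two sheets at infinity, one for each polarization or layer. Every irreducible component is shown to contain one of them, and Bragg reflection in a suitable lattice direction is shown to join the two. Layered coupling is a true exception: a bilayer with no constant symmetry is constructed whose Fermi surface is reducible at all energies.
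}}

\vspace{3ex}
\hrule

\section{Introduction}

An electromagnetic field of frequency $\omega\ne0$ in an isotropic photonic crystal satisfies
\begin{equation}\label{maxwell}
 \curl E=i\omega\mu H,\qquad \curl H=-i\omega\eps E,
\end{equation}
in which $\eps$ and $\mu$ are positive functions, periodic under a lattice $\G\subset\RR^3$. They are assumed throughout to be of class $C^\infty$. The Fermi surface $F_\omega$ consists of the wavevectors $k\in\CC^3$ for which (\ref{maxwell}) has a nonzero solution equal to $e^{ik\cdot x}$ times a periodic field. It is invariant under the dual lattice $\G^*$. The terms \emph{irreducible} and \emph{component} always refer to its image in $\CC^3/\G^*$.

Kuchment and Vainberg \cite{KV00,KV06} discovered that irreducibility obstructs the creation of embedded eigenvalues by a local defect. Shipman \cite{Sh14} showed that the obstruction can be absent when the field has two components: on a symmetric bilayer graph, one component of the Fermi surface can carry propagating waves while the other supports a bound state. He then found bilayer quantum graphs whose Fermi surface is reducible without any symmetry \cite{Sh20}; see also \cite{FLS}. Light has two polarizations, so these results raise the question of whether a photonic crystal can behave in the same way. Embedded states, or bound states in the continuum, are much sought after in optics \cite{Hsu}.

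Irreducibility is well understood for discrete Schr\"odinger operators \cite{Liu22}. For the continuous scalar Schr\"odinger operator, the Fermi surface was treated in \cite{BKT,KV00} for separable and partially separable potentials. Irreducibility of the Bloch variety, in which the energy is an additional variable, was proved by Kn\"orrer and Trubowitz \cite{KT} in dimension two and recently by Liu \cite{Liu26} in all dimensions. The survey \cite{Ku16} describes the background. For the Maxwell system, Morame \cite{Mo} proved that the crystal without a defect has no nonzero eigenvalue. None of these works decides whether the two polarizations lie on one component of $F_\omega$.

Call a periodic function a \emph{laminate} if it depends on a single variable $b\cdot x$, and a \emph{multilaminate} if it is a finite sum of laminates. The results of this article are the following.
\begin{enumerate}
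\item {\slshape Dielectric crystals ($\mu$ constant).} If $\eps$ is not constant, $F_\omega$ has at most two components. If $\sqrt\eps$ is not a multilaminate, {\em $F_\omega$ is irreducible for every $\omega\neq0$} (Theorem~\ref{thm:maxwell}, which also treats variable $\mu$). The hypothesis holds for every nonconstant crystal having a maximal connected homogeneous region that is not a convex polyhedron. It therefore holds for arrays of particles, voids, or rods in a connected uniform host, once the interfaces are smoothed.
\item {\slshape Continuous bilayers.} The same is true of $-\Delta+V(x)$ in $\RR^3$, for a Hermitian $2\times2$ potential with non-scalar mean. The coupling between the layers takes the place of the refractive index (Theorem~\ref{thm:bilayer}).
\item {\slshape Local defects.} In these irreducible cases, {\em a square-integrable field at a frequency interior to a band vanishes outside the defect}, whatever the nature of the defect. A smooth isotropic defect creates no eigenvalue there (Theorem~\ref{thm:embedded}).
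\item {\slshape Laminated coupling.} There is a continuous bilayer without constant symmetry whose Fermi surface is reducible at every energy (Proposition~\ref{prop:example}).
\end{enumerate}
The question of which multilaminates give reducible Fermi surfaces is not settled here. Discontinuous and anisotropic background media are not treated.

The proof takes place at large $\im k$. It uses three known devices: the reduction of (\ref{maxwell}) to a matrix Schr\"odinger equation, due to Colton and P\"aiv\"arinta \cite{CP}; the appearance of one-dimensional operators at infinity, from \cite{KT,BKT}; and the sorting of Fourier modes into resonant clusters, as in \cite{FKT,Pa}. The two polarization sheets stay apart at typical points at infinity. They are joined only at certain Bragg resonances, and a component must be followed to such a resonance past an unbounded number of crossings.

Section~\ref{sec:direction} analyzes a single lattice direction. Section~\ref{sec:two} puts bilayers and photonic crystals into a common form. Section~\ref{sec:infinity} shows how to follow a component near infinity, and Section~\ref{sec:main} proves the main theorems. Section~\ref{sec:reducible} presents the reducible example.

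\section{Analysis of a single lattice direction}\label{sec:direction}

The Fourier coefficients of a periodic function $f$ are denoted by $\hat f(c)$, $c\in\G^*$. The dot product on $\CC^3$ is bilinear, $k^2=k\cdot k$, and $|k|$ is the Hermitian norm. For each primitive $b\in\G^*$, put $\hat b=b/|b|$ and fix $\nu_b=e_1+ie_2$, where $(e_1,e_2,\hat b)$ is a positively oriented orthonormal basis. Then
\begin{equation}\label{pq}
 k^2=(k\cdot\hat b)^2+p_b(k)\,q_b(k),\qquad p_b(k)=\nu_b\cdot k,\quad q_b(k)=\bar\nu_b\cdot k,\qquad \hat b\times\nu_b=-i\nu_b .
\end{equation}

\subsection{Laminates}

A smooth periodic function is a multilaminate exactly when its Fourier coefficients are supported on finitely many lines through the origin. Such functions are geometrically very special.

\begin{lemma}\label{lem:laminate}
If $f$ is a smooth multilaminate, each connected component $O$ of the interior of a level set of $f$ is a convex polyhedron, possibly unbounded.
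\end{lemma}

\begin{proof}
Write $f=\sum_jf_j(b_j\cdot x)$ with pairwise non-parallel $b_j$. Fix $j$. For each $i\ne j$, differentiate once in a direction orthogonal to $b_i$ but not to $b_j$. This shows that $f_j$ is a polynomial on the interval $I_j=b_j\cdot O$. Thus $f$ is a polynomial on the convex set $\bigcap_j\{b_j\cdot x\in I_j\}\supset O$. It is therefore constant there, and this set equals $O$.
\end{proof}

\subsection{Exchange of sheets for a $2\times2$ Hill operator}

Given $L>0$ and $2\times2$ matrices $V(n)$, $n\in\ZZ$, define the operator $h(t)$ in $\ell^2(\ZZ;\CC^2)$ by
\begin{equation}\label{hill}
 h(t)_{n,n'}=(t+nL)^2\delta_{nn'}+V(n-n'),\qquad t\in\CC .
\end{equation}
It is not assumed to be self-adjoint for real $t$.

\begin{proposition}\label{prop:hill}
Let $V(0)=\diag(a_1,a_2)$ with $\gamma=|a_1-a_2|>0$. Suppose that $|V(n)_{12}|=|V(-n)_{21}|$ for all $n$ and that these numbers are not all zero. Suppose that $L^{-1}$ and $\delta=\sum_{n\ne0}\|V(n)\|$ are sufficiently small, depending only on $a_1$ and $a_2$. Then there is an integer $n_0$ with the following property. For every $T$, there is a smooth path of pairs $(t,z)$, with $z$ an algebraically simple eigenvalue of $h(t)$, such that $\im t>T$ at both ends and
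\[
 |t^2+a_1-z|<\gamma/10\ \text{ at the start},\qquad |(t-n_0L)^2+a_2-z|<\gamma/10\ \text{ at the end}.
\]
\end{proposition}

\begin{proof}
Choose $n_0$ so that $m=|V(n_0)_{12}|$ is maximal; then $n_0\neq0$. Use the coordinates
\[
 w_1=t^2+a_1-z,\qquad w_2=(t-n_0L)^2+a_2-z,
\]
which are two of the diagonal entries of $h(t)-z$. Two others are $w_1+a_2-a_1$ and $w_2+a_1-a_2$. The difference $w_2-w_1$ is an affine function of $t$ with real slope. When its real part is bounded, $\mathrm{Re}\,t=n_0L/2+O(1/L)$. If in addition $w_1$ or $w_2$ is bounded, all remaining diagonal entries exceed $L^2/2$ in modulus.

On the bidisc $|w_1|,|w_2|<\gamma/2$, eliminate all but the first two of these modes by a Neumann series. The eigenvalue equation becomes
\begin{equation}\label{handle}
 (w_1+r_{11})(w_2+r_{22})=r_{12}r_{21},
\end{equation}
with holomorphic $r_{ij}=O(\delta)$. Every term in the series for $r_{12}$ contains a factor $V(n)_{12}$. The index of this factor is determined by those of the others, so the terms with $j$ factors sum to at most $jm(C\delta)^{j-1}$. Hence $r_{12}=V(n_0)_{12}+O(m\delta)$ never vanishes. The same holds for $r_{21}$.

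Consider the curve (\ref{handle}) in $|w_1|,|w_2|<\gamma/3$. By Rouch\'e's theorem, its part in $|w_2|>\gamma/4$ is a single graph $Z_1$, on which $w_1=O(\delta)$. Its part in $|w_1|>\gamma/4$ is a single graph $Z_2$, on which $w_2=O(\delta)$. Suppose that the irreducible component containing $Z_1$ does not contain $Z_2$. It then stays in $|w_1|\le\gamma/4$, so it is a graph over the whole $w_2$-disc. On this graph $w_2+r_{22}$ has a zero, again by Rouch\'e's theorem. This contradicts $r_{12}r_{21}\ne0$. Thus $Z_1$ and $Z_2$ lie on one component. The eigenvalue is simple on $Z_1$, hence on the complement of a discrete subset of this component, and a path in that complement joins $Z_1$ to $Z_2$.

Extend both ends of the path by letting $\im t\to+\infty$ in such a way that $w_2-w_1$ has bounded real part and stays at distance $\gamma/8$ from $0$ and from $a_2-a_1$. The relevant eigenvalue of the diagonal part of $h(t)$ stays at distance $\gamma/8$ from all the others. The eigenvalue $z$ therefore remains simple and within $O(\delta)$ of it.
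\end{proof}

\section{Two-component operators: Bilayers and photonic crystals}\label{sec:two}

\subsection{The Fermi surface in Fourier variables}

Write $\eta=\im k$. For a real unit vector $e$ and a large constant $R_0$, let
\[
\Omega_e=\{k\in\CC^3:\ |\eta|>R_0,\ e\cdot\eta>|\eta|/4\}.
\]
A \emph{hypersurface} is a closed analytic subset of $\CC^3$ of pure dimension two. It is the zero set of an entire function.

\begin{definition}\label{def:two}
A $\G^*$-periodic hypersurface $F$ is of \emph{two-component type} if, for each $e$, there are holomorphic $2\times2$ matrices $\Vv_{c,c'}(k)=\Vv_{c-c',0}(k+c')$ on $\Omega_e$, indexed by $c,c'\in\G^*$, with the following properties.
\begin{enumerate}
\item For every $N$, $\|\Vv_{c,0}(k)\|\le C_N(1+|c|)^{-N}|k|/|\eta|$, with $C_N$ independent of $e$.
\item A point $k\in\Omega_e$ lies in $F$ if and only if the matrix
\[
 \Lf(k)=D(k)+\Vv(k),\qquad D(k)=\diag\big((k+c)^2\big)_{c\in\G^*},
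\]
annihilates a nonzero rapidly decreasing sequence.
\item $\Vv_{0,0}(k)\to A=\diag(a_1,a_2)$ as $k\to\infty$ with $k^2$ bounded.
\item For primitive $b$ and $n\in\ZZ$, $\Vv_{nb,0}(k)\to V_b(n)$ as $k\to\infty$ within a bounded distance of the line $\CC\nu_b$. The limits satisfy $|V_b(n)_{12}|=|V_b(-n)_{21}|$.
\end{enumerate}
The limits must not depend on $e$. The vector $b$ is \emph{coupling} if $V_b(n)_{12}\ne0$ for some $n$.
\end{definition}

Note that $V_b(0)=A$ and, by property (1), that $\sum_{n\neq0}\|V_b(n)\|\to0$ as $|b|\to\infty$.

A \emph{continuous bilayer} is an operator $-\Delta+V(x)$ in $L^2(\RR^3;\CC^2)$ with $V$ smooth, periodic, and Hermitian. The orthonormal basis of $\CC^2$ is always chosen to diagonalize $\hat V(0)$. The Fermi surface at energy $\lambda\in\CC$ is the set where the Fredholm operator $(-i\nabla+k)^2+V-\lambda$ on the torus, of index zero, is not invertible. Locally it is the zero set of a determinant. For fixed $C$ and large $\eta$,
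\begin{equation}\label{tube}
 \mathrm{vol}\,\{\xi\in\RR^3:\ |(\xi+i\eta)^2|\le C\}=O(|\eta|^{-1}),
\end{equation}
since this set lies within $O(|\eta|^{-1})$ of a circle of radius $|\eta|$. So all $(k+c)^2$ are large for some $k$, and the Fermi surface is not all of $\CC^3$. It is of two-component type, with $\Vv_{c,0}=\hat V(c)-\lambda\delta_{c0}$.

\subsection{Reduction of the Maxwell system}

Following \cite{CP}, put
\[
 X=\sqrt\eps\,E,\quad Y=i\sqrt\mu\,H,\quad \alpha=\nabla\log\sqrt\eps,\quad\beta=\nabla\log\sqrt\mu,\quad\kappa=\omega\sqrt{\eps\mu},
\]
so that $\nabla\kappa=\kappa(\alpha+\beta)$. For arbitrary fields $U=(X,Y)$, define
\begin{align*}
 G_1&=\curl X-\alpha\times X-\kappa Y, & f_1&=\dv X+\alpha\cdot X,\\
 G_2&=\curl Y-\beta\times Y-\kappa X, & f_2&=\dv Y+\beta\cdot Y .
\end{align*}
The system (\ref{maxwell}) is $G_1=G_2=0$. One computes that
\begin{gather}
 (\dv-\beta\cdot)\,G_2=-\kappa f_1,\label{div}\\
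 \begin{split}
 &-\Delta X+\big(\dv\alpha+|\alpha|^2-\kappa^2\big)X-2(\nabla\alpha)X-2\nabla\kappa\times Y\\
 &\hspace{12em}=\curl G_1+\alpha\times G_1+\kappa G_2-(\nabla-\alpha)f_1 .
 \end{split}\label{second}
\end{gather}
To obtain (\ref{second}), write $-\Delta=\curl\curl-\nabla\dv$ and expand $\curl(\alpha\times X)+\nabla(\alpha\cdot X)$; the terms $(\alpha\cdot\nabla)X$ cancel. Both identities remain valid after exchanging $(X,\alpha,1)$ with $(Y,\beta,2)$. Thus every solution of (\ref{maxwell}) is smooth and satisfies
\begin{equation}\label{six}
 -\Delta U+\mathbf V(x)U=0,
\end{equation}
where the smooth periodic $6\times6$ matrix $\mathbf V$ is read off from the left side of (\ref{second}).

\begin{proposition}\label{prop:maxwell}
For every $\omega\in\CC\setminus\{0\}$, the Fermi surface $F_\omega$ is of two-component type, with
\begin{equation}\label{data}
 a_1-a_2=\text{\rm the mean of }\ |\alpha|^2-|\beta|^2,\qquad V_b(n)_{12}=V_b(n)_{21}=-2n|b|\,\hat\kappa(nb).
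\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal M(k)$ be the operator $(E,H)\mapsto(i\eps^{-1}\curl H,-i\mu^{-1}\curl E)$ on periodic fields, with $\nabla$ replaced by $\nabla+ik$. Its domain is $H(\curl)^2$. Suppose that $(E_j,H_j)$ tends weakly to zero in this space and that $(\mathcal M(k)-\omega)(E_j,H_j)\to0$ in $L^2$. Taking the divergence gives $\dv(\eps E_j)\to0$ in $H^{-1}$. In the decomposition $E_j=\nabla\phi_j+E_j'$ with $\dv E_j'=0$, compactness gives $E_j'\to0$ in $L^2$. Hence $\int\eps|E_j|^2\to0$. The same applies to $H_j$, and the equations then give convergence in $H(\curl)$. Thus $\mathcal M(k)-\omega$ has closed range and finite-dimensional kernel. Its index is constant in $(k,\omega)$ and vanishes for real values by self-adjointness. So $F_\omega$ is locally the zero set of a determinant. By (\ref{six}) and (\ref{tube}), it is a hypersurface.

Let $k\in\Omega_e$ and $U=\sum_cU_c\,e^{i(k+c)\cdot x}$, and put $u=e\cdot U=(e\cdot X,e\cdot Y)$. Write $(G_1,G_2)=\curl U-\mathbf PU$. The identity $e\times(\zeta\times X)=\zeta(e\cdot X)-(e\cdot\zeta)X$ shows that the equations $e\times G_1=e\times G_2=0$ are equivalent to
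\[
 U=\mathcal Nu+\mathcal TU,\qquad (\mathcal Nu)_c=\frac{k+c}{e\cdot(k+c)}\,u_c,\qquad(\mathcal TU)_c=\frac{i\,e\times(\mathbf PU)_c}{e\cdot(k+c)} .
\]
Since $|e\cdot(k+c)|\ge|\eta|/4$ for every $c$, the entries of $\mathcal T$ are $O(|\eta|^{-1}(1+|c-c'|)^{-N})$. So are those of $(1-\mathcal T)^{-1}-1$, by the Neumann series. Define
\[
 \Vv(k)=e\cdot\mathbf V\,(1-\mathcal T)^{-1}\mathcal N .
\]
Property (1) is immediate. If $U\ne0$ solves the Maxwell system, then $u\ne0$, and the $e$-components of (\ref{six}) give $\Lf(k)u=0$.

Conversely, let $\Lf(k)u=0$ and put $U=(1-\mathcal T)^{-1}\mathcal Nu$. Then $e\cdot U=u$ and $G_j=g_je$ with scalar $g_j$. Identity (\ref{div}) and the $e$-component of (\ref{second}) become
\[
 (\partial_e-e\cdot\beta)g_2=-\kappa f_1,\qquad(\partial_e-e\cdot\alpha)f_1=\kappa g_2 .
\]
On the Fourier side, $\partial_e$ has an inverse of norm at most $4/R_0$. Hence $g_2=0$, and likewise $g_1=0$. This proves property (2).

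For $|k|=O(|\eta|)$, the matrix $\Vv_{c,0}(k)$ is obtained, up to $O(|\eta|^{-1})$, by applying the four $3\times3$ blocks of $\hat{\mathbf V}(c)$ to $k/(e\cdot k)$ and taking $e$-components. For $c=0$ the off-diagonal blocks vanish, and the diagonal ones are the means of the scalars $|\alpha|^2-\kappa^2$ and $|\beta|^2-\kappa^2$. In the limit of property (4), $k/(e\cdot k)\to\nu_b/(e\cdot\nu_b)$. The off-diagonal blocks for $c=nb$ are $-2i\hat\kappa(nb)\,nb\,\times$, and (\ref{pq}) gives (\ref{data}). The equality of moduli holds because $\sqrt{\eps\mu}$ is real.
\end{proof}

\section{Following a component near infinity}\label{sec:infinity}

In this section, $F$ is of two-component type with $\gamma=|a_1-a_2|>0$. Fix a large number $M$, depending only on $a_1$, $a_2$, and the constants $C_N$. Fix also a finite set $\Cc\subset\G^*$ containing $0$. The large parameter is $R$, and
\[
 \ell=R^{1/100},\qquad\rho=R^{-3/4}.
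\]
A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. The vector $e$ belongs to a finite set that does not depend on $R$. The matrix $\Lf(k)$ is used only within unit distance of the region
\begin{equation}\label{range}
 R/2\le|\eta|\le3R,\qquad e\cdot\eta\ge|\eta|/2 .
\end{equation}

In this region, $F$ is close to the union of the lattice translates of the cone $Q=\{\zeta\in\CC^3:\zeta^2=0\}$. Translates by nearby lattice vectors interact strongly where they cross, but those places can be avoided. Translates by distant vectors cross very often, but their interaction is negligible.

\subsection{Resonant clusters}

A site $c\in\G^*$ is \emph{resonant} at $k$ if $|(k+c)^2|\le2M$. Since $|\zeta^2|\ge|\zeta|^2-2|\im\zeta|^2$, such a site has $|k+c|\le6R$, and there are $O(R^3)$ of them. Call $k$ \emph{separated} if any two distinct resonant sites within distance $\ell$ of each other both belong to $\Cc$. At a separated point, the resonant sites in $\Cc$, if any, form the \emph{central cluster}. Every other resonant site forms a cluster by itself.

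Let $\Lambda=\{c\in\G^*:|c|\le\ell/3\}$. The \emph{model surface} $Z$ is the zero set of the determinant of the finite submatrix of $\Lf(k)$ with indices in $\Lambda$.

\begin{lemma}\label{lem:block}
Let $k_0$ be separated. There are uniformly bounded holomorphic functions on the ball $|k-k_0|\le1/R$, denoted by $d_0$ for the central cluster and by $d_c$ for each other cluster $\{c\}$, with the following properties.
\begin{enumerate}
\item The zero sets of $d_0$ and $d_c$ in the ball are $Z$ and $Z-c$.
\item At each point of $F$ in the ball, one of these functions is negligible.
\item $\nabla d_c(k)=\theta_c(k)\,(k+c)+O(1)$ with a bounded scalar $\theta_c$. This includes $c=0$.
\item If a cluster consists of one site $c$, its function is $\det\big((k+c)^2+A+O(1/M)\big)$, with a constant independent of $M$.
\end{enumerate}
If only one site $c$ is resonant, $F$ itself is the zero set in the ball of a holomorphic function of the form in (4).
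\end{lemma}

\begin{proof}
Let $P$ project onto the sites that are resonant at $k_0$. Throughout the ball, the other sites satisfy $|(k+c)^2|\ge M$, and also $|(k+c)^2|\ge|k+c|^2/2$ if $|k+c|\ge7R$. The matrix $K=\Vv(1-P)D^{-1}$ therefore has entries $O(M^{-1}(1+|c-c'|)^{-N})$. For large $M$, its row and column sums are at most $1/2$. Eliminating the nonresonant sites shows that $k\in F$ if and only if the Schur complement
\begin{equation}\label{schur}
 S(k)=PD+\sum_{j\ge0}P(-K)^j\Vv P
\end{equation}
is singular.

An entry of $K^j\Vv P$ is a sum over lattice paths with $j+1$ steps. A path of diameter at least $r\geq1$ has a step of length at least $r/(j+1)$. Such paths contribute $O\big(2^{-j}(j+1)^{N+1}r^{-N}\big)$ for every $N$. Consequently the entries of $S$ between different clusters are negligible. In the central block, the paths leaving $\Lambda$ may be dropped, and in the block of $\{c\}$, those leaving $c+\Lambda$. What remains of each block is the Schur complement, onto the cluster, of the submatrix of $\Lf$ on $\Lambda$ or $c+\Lambda$. Define $d_0$ and $d_c$ to be the determinants of these bounded matrices. This gives (1) and (2). Part (4) and the last sentence follow from (\ref{schur}) and property (3) of Definition~\ref{def:two}.

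For (3), regard $d_c$ as a function of the entries of $D$ and $\Vv$. By Cauchy's estimate, $\nabla\Vv$ obeys the same bounds as $\Vv$, so its contribution is $O(1)$. By the estimate on paths, the derivative of $d_c$ with respect to $D_{c'}=(k+c')^2$ decreases rapidly in $|c'-c|$. Finally, $\nabla D_{c'}=2(k+c)+2(c'-c)$.
\end{proof}

For a one-site cluster, part (4) and Cauchy's estimate show that, in the ball of half the radius,
\begin{equation}\label{simple}
 d_c(k)=o(1)\quad\Longrightarrow\quad\min_j|(k+c)^2+a_j|<\gamma/10\ \text{ and }\ |e\cdot\nabla d_c(k)|\gtrsim R .
\end{equation}
Wherever $|e\cdot\nabla d_c|\gtrsim R$, one has $|\theta_c|\gtrsim1$, and the zero set of $d_c$ is a graph of bounded slope over the complex plane $e^\perp$.

\subsection{Avoiding nearby resonances}

Call a primitive $b\in\G^*$ \emph{short} if $|b|\le\ell$. The sets $p_b(\G^*)$ and $q_b(\G^*)$ are lattices in $\CC$ with spacing $\gtrsim1/\ell$, because $|p_b(c)|=|b\times c|/|b|$. Put
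\[
 \delta_b(k)=\min_{c\in\G^*}\min\big\{|p_b(k+c)|,\ |q_b(k+c)|\big\}.
\]
Call $k$ \emph{free} if, for every short $b$, either $|\eta\cdot b|>3M$ or $\delta_b(k)\ge\rho$.

Suppose that $c$ and $c+nb$ are both resonant at $k$, with $b$ primitive and $0<|nb|\le\ell$. Subtraction gives $|2(k+c)\cdot b+nb^2|\le4M$. In particular $(k+c)\cdot\hat b=O(\ell)$. By (\ref{pq}), the product of $p_b(k+c)$ and $q_b(k+c)$ is $O(\ell^2)$, whereas one of the factors has modulus $\gtrsim R$. Thus
\begin{equation}\label{near}
 |\eta\cdot b|\le2M\qquad\text{and}\qquad\min\big\{|p_b(k+c)|,|q_b(k+c)|\big\}=O(\ell^2/R).
\end{equation}
It follows that, {\em within distance $R^{-7/8}$ of a free point, distinct resonant sites are more than $\ell$ apart.}

Let $\zeta\in Q$ be within $O(1/R)$ of a free point, and let $c\in\Cc$ and $j\in\{1,2\}$. By Lemma~\ref{lem:block}(4) and Rouch\'e's theorem, there is exactly one point
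\[
 k=\zeta-c+te\in Z\qquad\text{with}\qquad t=O(1/R),\quad|(k+c)^2+a_j|<\gamma/4 .
\]
It depends continuously on $\zeta$. Call it the \emph{lift of $\zeta$ to sheet $j$ with center $c$}.

Let $\Aa\subset\RR^3$ be the set of $\eta$ with $R<|\eta|<2R$ that make an angle greater than $R^{-1/4}$ with every vector $b\times b'$, for $b$ and $b'$ short and not parallel. There are $O(\ell^6)$ excluded directions. They are directions of lattice vectors of length at most $\ell^2$, so distinct ones make angles $\gtrsim\ell^{-4}$. The excluded cones are therefore thin and disjoint. Hence $\Aa$ is open and connected, and its convex hull contains the ball $|\eta|<R$. Distinct planes $b^\perp$ with $b$ short meet at angles $\gtrsim\ell^{-2}$, so that
\begin{equation}\label{onewall}
 \text{at most one such plane passes within $3R^{1/3}$ of a given point of $\Aa$.}
\end{equation}
Call $k$ \emph{generic} if $\eta$ is within $R^{1/3}$ of $\Aa$ and, for every short $b$, either $|\eta\cdot\hat b|>R^{1/4}$ or $\delta_b(k)\ge3\rho$. Generic points are free, and both notions are $\G^*$-periodic.

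\begin{lemma}\label{lem:generic}
Every nonempty $\G^*$-periodic hypersurface $B$ contains a generic point when $R$ is sufficiently large.
\end{lemma}

\begin{proof}
Write $B=\{f=0\}$ with $f$ entire. Bochner's tube theorem \cite[Theorem~2.5.10]{Ho} states that a function holomorphic on $\RR^3+i\Aa$, with $\Aa$ open and connected, extends to the convex hull of that tube. If $B$ missed this tube, the theorem applied to $1/f$ would show that $B$ has no point with $|\eta|<R$. So $B$ has a point with imaginary part $\eta_0\in\Aa$.

Suppose that $B$ has no generic point. Then $|\eta_0\cdot\hat b|\le R^{1/4}$ for some short $b$. Let $k'$ range over the connected set of complex vectors orthogonal to $b$ whose imaginary part is within distance $1$ of the projection of $\eta_0$ to $b^\perp$. Consider the compact cylinders
\[
 \{k'+t\hat b:\ |\im t|\le2R^{1/4}\}\,/\,\ZZ b .
\]
By (\ref{onewall}), their boundaries consist of generic points and thus miss $B$. The set of $k'$ whose cylinder meets $B$ is nonempty, closed by compactness, and open by Hurwitz's theorem. So every cylinder meets $B$. Since $p_b$ and $q_b$ are coordinates for $k'$, one can choose $\delta_b(k')\ge3\rho$. All points of that cylinder are generic, which is a contradiction.
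\end{proof}

\begin{lemma}\label{lem:connect}
Let $\zeta,\zeta'\in Q$ lie within $O(1/R)$ of generic points, and let their imaginary parts make angles at most $50^\circ$ with $e$. Then they are joined by a path in $Q$, of length $O(R^7)$, that satisfies (\ref{range}) and stays within $O(1/R)$ of the set of free points.
\end{lemma}

\begin{proof}
The map $\im:Q\setminus\{0\}\to\RR^3\setminus\{0\}$ is a circle bundle. So $\zeta$ and $\zeta'$ are joined by a path in $Q$ whose imaginary part stays within $R^{1/3}+1$ of $\Aa$ and within $55^\circ$ of $e$. Where $|\eta\cdot\hat b|\le2R^{1/5}$ for a short $b$, one may assume that $\delta_b\ne0$, since $\{\delta_b=0\}$ has real codimension two in $Q$. By (\ref{onewall}), at most one pair $\pm b$ is involved at any point.

At such a point, if $p_b$ is within $\rho$ of its lattice, push it radially away from the lattice point to distance $\rho$. Do the same with $q_b$. Continue the coordinate $\zeta\cdot\hat b=\sqrt{-p_bq_b}$ along the motion; this is possible because $p_bq_b\ne0$. The point remains on $Q$ and moves by $O(\sqrt{R\rho}\,)=O(R^{1/8})$. Carry out the full motion where $|\eta\cdot\hat b|\le R^{1/5}$, and a fraction of it that decreases continuously to zero at $|\eta\cdot\hat b|=2R^{1/5}$. The endpoints do not move, and the new path consists of free points.

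The part of $Q$ in question is covered by $O(R^8)$ balls of radius $1/R$. Replace the path by one that runs through a chain, without repetition, of the balls that it meets.
\end{proof}

\subsection{Continuation past distant resonances}

A path in $Z$ is \emph{regular} if it has length at most $R^{10}$ and each of its points satisfies (\ref{range}), is separated, has a nonempty central cluster, and satisfies $|e\cdot\nabla d_0|\gtrsim R$. By (\ref{simple}), the lifts of the paths in Lemma~\ref{lem:connect} are regular.

\begin{lemma}\label{lem:transport}
Let $B\subset F$ be a $\G^*$-periodic hypersurface containing a generic point $k_0$ whose imaginary part is within $50^\circ$ of $e$. There is a point $k_1\in Z$, within $O(R^{-2})$ of a translate of $k_0$ and lying on sheet $1$ or $2$ with center $0$, such that $B$ passes within $O(R^{-7})$ of the endpoint of every regular path that starts at $k_1$.
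\end{lemma}

\begin{proof}
Let $\mathcal Y=\{y\in\CC^3:e\cdot y=0,\ |y|\le R^{-7}\}$. Its four-dimensional measure is of order $R^{-28}$.

{\slshape The starting sheet.} Apply Lemma~\ref{lem:block} at $k_0$ with $\{0\}$ in place of $\Cc$, and write points as $k_0+y+te$ with $y\in\mathcal Y$. By (\ref{simple}), each point of $F$ with $|t|\le R^{-3}$ is at negligible distance, in the variable $t$, from one of $O(R^3)$ graphs $t=t_c(y)$. These have bounded slope and lie in $Z-c$. There is a circle $|t|=r\le R^{-3}$ at distance $\gtrsim R^{-6}$ from all the $t_c(0)$. It misses $F$ for every $y\in\mathcal Y$. Since $k_0\in B$, the argument principle shows that $B$ has a point inside this circle for every $y\in\mathcal Y$. So there are a single site $c$ and a set $\mathcal Y_1\subset\mathcal Y$, of measure at least $R^{-32}$, over which $B$ has a point at negligible distance from $t_c(y)$. Put $k_1=k_0+c+t_c(0)e$.

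{\slshape Displaced paths.} Let $k(s)$ be a regular path from $k_1$, parameterized by arc length. For $y\in\mathcal Y$, let $k(s,y)=k(s)+y+O(R^{-7})e$ be the nearby point of $Z$. It is uniformly Lipschitz in $s$. Put $\sigma=R^{-50}$. Call $y$ \emph{bad} if $|d_c(k(s,y))|\le\sigma$ for some $s$ and some noncentral cluster $\{c\}$ at $k(s)$.

Fix $s$ and $c$, and suppose that $|d_c(k(s,y))|\le2\sigma$ for some $y$. Then $|\theta_c|\gtrsim1$ at this point $k$, by (\ref{simple}). By Lemma~\ref{lem:block}(3), the tangent plane of $Z$ is within an angle $O(1/R)$ of $\{v:k\cdot v=0\}$. For a unit tangent vector $v$, this gives $k\cdot v=O(1)$ and therefore
\[
 v\cdot\nabla d_c=\theta_c\,c\cdot v+O(1).
\]
A site of $\Cc$ is resonant, so $k^2=O(R)$. The real and imaginary parts of $k$ are thus nearly orthogonal and of nearly equal length. The distance from the \emph{real} vector $c$ to the line $\CC k$ is then at least $(2^{-1/2}-o(1))|c|$. Hence some unit tangent vector satisfies $|c\cdot v|\ge|c|/2\ge\ell/4$. The holomorphic function $y\mapsto d_c(k(s,y))$ consequently has a derivative of size $\gtrsim\ell$. Its second derivatives are $O(R^2)$, so its gradient is nearly constant on $\mathcal Y$. The set where its modulus is at most $2\sigma$ therefore has measure $O(\sigma^2)$.

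Now let $s$ run through a grid of mesh $\sigma R^{-2}$, which has $O(R^{12}/\sigma)$ points. The function $d_c$ does not depend on the center of the ball in which it is constructed, and its gradient is $O(R)$. By (\ref{simple}), a site at which it is small remains resonant at the nearest grid point. So a bad $y$ satisfies $|d_c(k(s,y))|\le2\sigma$ for some grid point $s$ and one of $O(R^3)$ sites $c$. The bad set has measure $O(\sigma R^{15})=O(R^{-35})$, and some $y\in\mathcal Y_1$ is not bad.

For this $y$, consider the discs $\{k(s,y)+te:|t|\le\sigma R^{-2}\}$. On their boundaries, $|d_0|\gtrsim\sigma/R$, and $|d_c|\ge\sigma/2$ for all other clusters. By Lemma~\ref{lem:block}(2), the boundaries miss $F$. The first disc meets $B$, so the last does too, by the argument principle.
\end{proof}

\section{Coupling in infinitely many directions}\label{sec:main}

\subsection{Main theorem: Irreducibility of the Fermi surface}

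\begin{theorem}\label{thm:main}
Let $F$ be of two-component type with $a_1\ne a_2$. Then $F$ has either one or two components. If infinitely many primitive vectors are coupling, then $F$ is irreducible.
\end{theorem}

\begin{proof}
In the case of infinitely many coupling vectors, fix one, $b$, so long that Proposition~\ref{prop:hill} applies with $L=|b|$ and $V(n)=V_b(n)$. Fix the resulting path $(t,z)$, with $T=1+3M/L$. Let $\Cc$ be a finite subset of $\ZZ b$ that contains every $nb$ for which $|(t+nL)^2-z|\le3M$ somewhere on this path. It contains $0$ and $-n_0b$. For the first assertion alone, take any primitive $b$ and $\Cc=\{0\}$.

\smallskip
{\slshape Step 1: A point with a single resonant site.} Fix $\nu=e'+ie''$, with $e'$ and $e''$ orthonormal, such that $|\nu\cdot c|\gtrsim|c|^{-1}$ for all nonzero $c\in\G^*$. Almost every choice has this property. Indeed, the set of choices with $|\nu\cdot c|<r|c|^{-1}$ has measure $O(r^2|c|^{-4})$, which is summable over $c$. Fix a unit vector $e_*$ in the intersection of $b^\perp$ with the span of $e'$ and $e''$.

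Consider the points $\tau\nu\in Q$ with $R<|\tau|<2R$. If $c\ne0$ and
\[
 |(\tau\nu+c)^2|=|2\tau\,\nu\cdot c+c^2|\le3M,
\]
then $|c|\gtrsim R^{1/3}$ and $|\nu\cdot c|\gtrsim|c|^2/R$. So $\tau$ lies in a disc of radius $O(R|c|^{-2})$. These discs have total area $o(R^2)$. The values of $\tau$ for which $\tau\nu$ is not generic have relative area $O(\ell^6R^{-1/4}+\ell^5R^{-3/4})=o(1)$. There is therefore a generic $\zeta_*\in Q$, with imaginary part within $10^\circ$ of $e_*$, such that $|(\zeta_*+c)^2|>3M$ for all $c\ne0$.

For $j=1,2$, let $N_j$ be the set of $k=\zeta_*+y+te_*$ with $y\in e_*^\perp$, $|y|<R^{-2}$, $|t|<1$, and $|k^2+a_j|<\gamma/3$. Here $t=O(1/R)$ with a constant independent of $M$, so only the site $0$ is resonant in $N_j$. By the last sentence of Lemma~\ref{lem:block} and Rouch\'e's theorem, $F\cap N_j$ is a holomorphic graph over the ball of values of $y$. Exactly one component of $F$ meets it. It suffices to prove that every component meets $N_1$ or $N_2$ for large $R$, and that every component meets $N_2$ in the case of infinitely many coupling vectors.

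\smallskip
{\slshape Step 2: At most two components.} Let $B\subset\CC^3$ be the full preimage of a component. By Lemma~\ref{lem:generic}, it contains a generic point. Take $e$, from a fixed finite set, within $1^\circ$ of the imaginary part of this point. Let $\zeta'\in Q$ have imaginary part in $\Aa$, within $50^\circ$ of $e$, and at distance greater than $2R^{1/4}$ from the planes orthogonal to short vectors. Such points exist in directions that become dense in this cone as $R\to\infty$. Lemmas~\ref{lem:connect} and~\ref{lem:transport} show that $B$ has a point within $O(1/R)$ of $\zeta'$, and this point is again generic. After at most five such moves, $B$ has a generic point whose imaginary part is within $10^\circ$ of $e_*$.

From now on $e=e_*$. Let $k_1$ be given by Lemma~\ref{lem:transport}, and let $j$ be its sheet. Lemma~\ref{lem:connect} provides a regular path from $k_1$ to the lift of $\zeta_*$ to sheet $j$. So $B$ meets $N_j$, and the first assertion is proved. For the second, it remains to treat $j=1$.

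\smallskip
{\slshape Step 3: A regular path that changes sheets.} Choose $\tau$ so that $\im(\tau\nu_b)$ lies in $\Aa$ and within $10^\circ$ of $e$, and so that $2\tau$ is at distance at least $\rho$ from $q_b(\G^*)$. Put
\[
 k(t,z)=t\hat b+\tau\nu_b-\frac{z}{4\tau}\,\bar\nu_b ,
\]
so that
\[
 (k+nb)^2=(t+nL)^2-z,\qquad p_b(k)=-z/(2\tau),\qquad q_b(k)=2\tau .
\]
Let $(t,z)$ lie in a small fixed neighborhood of the path from Proposition~\ref{prop:hill}.

The point $k(t,z)$ is separated. Indeed, let $c$ be a resonant site within distance $\ell$ of another. By (\ref{near}) and (\ref{onewall}), their difference is a multiple of $b$. Since $|q_b(k+c)|\ge\rho$, (\ref{near}) gives $p_b(c)=O(\ell^2/R)$. Thus $p_b(c)=0$, which means that $c\in\ZZ b$, and both sites belong to $\Cc$. The central cluster is nonempty, because every eigenvalue of $h(t)$ lies within $\sum_n\|V_b(n)\|\le M$ of some $(t+nL)^2$.

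Let $R\to\infty$ in the series (\ref{schur}) for the central block. For each fixed $c\notin\ZZ b$, one has $(k+c)^2=2\tau p_b(c)+O(1)\to\infty$. So the terms whose lattice paths leave $\ZZ b$ tend to zero. The other terms converge by property (4) of Definition~\ref{def:two}. By dominated convergence, $d_0(k(t,z))$ tends, locally uniformly, to the determinant of the Schur complement of $h(t)-z$ onto the same sites. That determinant has a simple zero in $z$ at each point of the path. By Hurwitz's theorem and compactness, a change of $z$ by $o(1)$ produces a path in $Z$ on which $|\partial_zd_0|\gtrsim1$. Lemma~\ref{lem:block}(3) gives $\partial_zd_0=-\theta_0/2+O(1/R)$, and therefore $|e\cdot\nabla d_0|\gtrsim R$. The path is regular.

Both of its ends satisfy $\eta\cdot b>3M+L$, so they are free by (\ref{onewall}). The first end lies on sheet $1$ with center $0$, and the second on sheet $2$ with center $-n_0b$. Extend both by moving the underlying points $\zeta\in Q$, with $q_b$ fixed, until $\im\zeta\cdot\hat b$ has increased to $2R^{1/4}$. These extensions consist of free points and end at generic points.

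By Lemma~\ref{lem:connect}, one can now join $k_1$ to the first end along sheet $1$, and the second end to the lift of $\zeta_*$ along sheet $2$ with center $-n_0b$. The whole path is regular. By Lemma~\ref{lem:transport} and the periodicity of $B$, the set $B$ meets $N_2$.
\end{proof}

\begin{theorem}[Photonic crystals]\label{thm:maxwell}
Let $\eps$ and $\mu$ be smooth, positive, and $\G$-periodic, and suppose that
\begin{equation}\label{unequal}
 \int_{\RR^3/\G}|\nabla\log\eps|^2\,dx\ \ne\ \int_{\RR^3/\G}|\nabla\log\mu|^2\,dx .
\end{equation}
This holds in particular if $\mu$ is constant and $\eps$ is not. For every $\omega\in\CC\setminus\{0\}$, the Fermi surface $F_\omega$ has at most two components. If $\sqrt{\eps\mu}$ is not a multilaminate, then $F_\omega$ is irreducible.
\end{theorem}

\begin{proof}
By (\ref{data}), condition (\ref{unequal}) says that $a_1\ne a_2$. A primitive $b$ is coupling exactly when $\sqrt{\eps\mu}$ has a nonzero Fourier coefficient on $\ZZ b\setminus\{0\}$. Apply Theorem~\ref{thm:main}.
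\end{proof}

\begin{theorem}[Continuous bilayers]\label{thm:bilayer}
Let $-\Delta+V$ be a continuous bilayer for which $\hat V(0)$ is diagonal with distinct entries.
\begin{enumerate}
\item If $V_{12}$ is not a multilaminate, the Fermi surface is irreducible at every energy.
\item If $V_{12}=0$, it has exactly two components at every energy.
\item Suppose that $V$ is constant on a connected open set whose convex hull is $\RR^3$, as for a lattice of disjoint balls in a uniform background. Then reducibility at even one energy implies that the layers decouple, that is, $V_{12}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:main}. In part (2), $F$ is the union of the Fermi surfaces of two scalar operators. By (\ref{schur}), only the $j$th of these meets $N_j$, so $F$ is reducible. In part (3), $V_{12}$ is a multilaminate by part (1). It is constant by Lemma~\ref{lem:laminate}, and its mean is zero.
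\end{proof}

\subsection{Absence of embedded defect states}

A real frequency or energy is \emph{interior to a band} if one of the continuous band functions of $k\in\RR^3$ takes values on both sides of it. The first half of the following proof is the argument of Kuchment and Vainberg \cite{KV00}.

\begin{theorem}\label{thm:embedded}
Let $\eps$ and $\mu$ satisfy (\ref{unequal}), let $\sqrt{\eps\mu}$ not be a multilaminate, and let $\omega\ne0$ be interior to a band. If $(E,H)$ is square integrable and satisfies (\ref{maxwell}) outside a compact set $\mathcal K$, then it vanishes on the unbounded component of $\RR^3\setminus\mathcal K$. In particular, $\omega$ is not an eigenvalue of any Maxwell operator with smooth positive scalar coefficients that agree with $\eps$ and $\mu$ outside a compact set.

The same holds for the bilayers of Theorem~\ref{thm:bilayer}(1) at energies interior to a band, with bounded, compactly supported perturbations of $V$.
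\end{theorem}

\begin{proof}
The proof is written for the Maxwell system; for bilayers, the equation itself replaces (\ref{six}). Multiply the field by a smooth cutoff that vanishes near $\mathcal K$ and equals $1$ near infinity. Let $U=(X,Y)$ be the result, rescaled as before, and let
\[
 \hat U(k)(x)=\sum_{g\in\G}U(x+g)\,e^{-ik\cdot(x+g)}
\]
be its Floquet transform. This is a locally square-integrable function of $k\in\RR^3$ with values in $L^2(\RR^3/\G)$. The cut-off field satisfies (\ref{maxwell}) with a source in $C_0^\infty$, whose transform is entire. Since $\mathcal M(k)-\omega$ is a holomorphic Fredholm family, $\hat U$ extends meromorphically to $\CC^3$. Its polar set is a periodic hypersurface contained in $F_\omega$. By Theorem~\ref{thm:maxwell}, that set is either empty or equal to $F_\omega$.

Suppose that it equals $F_\omega$. The real points of $F_\omega$ separate $\RR^3$, whereas the real points of a complex curve have Hausdorff dimension at most one and cannot do so. There is therefore a real point at which $F_\omega$ is smooth and near which $\hat U=v/f^j$, with $j\ge1$, with $v$ holomorphic and nonvanishing, and with $f$ a local coordinate defining $F_\omega$. Self-adjointness makes $F_\omega$ invariant under conjugation, so $f$ can be chosen real on $\RR^3$. Then $\hat U$ is not locally square integrable, which is a contradiction. Hence $\hat U$ is entire.

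By (\ref{six}), $\big((-i\nabla+k)^2+\mathbf V\big)\hat U(k)=\hat J(k)$ with $J\in C_0^\infty$, so that $\|\hat J(k)\|\le Ce^{C|\eta|}$. Composing the operator on the left with $(1-\Delta)^{-1}$ gives $1+W(k)$, where $W$ is a polynomial with values in the Schatten class of order four. The functions $\det_4(1+W)\not\equiv0$ and $\det_4(1+W)\,(1+W)^{-1}$ are entire of finite order \cite[\S XI.9]{DS}. An entire quotient of such functions has finite order. Therefore
\[
 m(r)=\sup_{|\eta|\le r}\log^+\|\hat U(k)\|=O(r^n)\qquad\text{for some integer }n .
\]
If $|(k+c)^2|>\|\mathbf V\|_\infty+1$ for all $c$, then $\|\hat U(k)\|\le\|\hat J(k)\|$. By (\ref{tube}), this condition fails only on a fraction $O(1/r)$ of a unit ball centered at a point with $|\eta|=r$. The function $\log^+\|\hat U\|$ is periodic and subharmonic. The maximum principle and the sub-mean-value inequality give
\[
 m(r)\le Cr+Cr^{-1}m(r+1)
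\]
for large $r$. Each application lowers the exponent $n$ by one, until $m(r)=O(r)$. Shifting the contour in the inverse Floquet transform now shows that $U$ has compact support.

A solution of $|\Delta U|\le C|U|$ in a connected open set that vanishes on an open subset vanishes identically. This follows by applying the Carleman estimates of \cite[\S17.2]{Ho3} to each component. Together with (\ref{six}), it proves the first assertion. For a smooth isotropic defect, an equation of the form (\ref{six}) holds in all of $\RR^3$, so the field vanishes everywhere.
\end{proof}

\section{Laminated coupling: reducible case}\label{sec:reducible}

Some restriction on laminates is needed in Theorem~\ref{thm:maxwell}, because the fields in a layered dielectric split into TE and TM polarizations. For bilayers, laminated coupling permits reducibility without a constant symmetry. The following continuous counterpart of the quantum graphs of \cite{Sh20} uses a matrix form of the classical Darboux transformation \cite{Cr}.

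\begin{proposition}\label{prop:example}
There is a smooth, real symmetric, $2\pi$-periodic $2\times2$ potential $V(x_1)$, with non-scalar mean, such that only scalar matrices commute with all its values and the Fermi surface of $-\Delta+V(x_1)$, for $\G=2\pi\ZZ^3$, is reducible at every energy.
\end{proposition}

\begin{proof}
Write $x$ for $x_1$. For $s>0$, put
\[
 \phi_+=s\,e^{x+\sin x},\qquad\phi_-=2\phi_+\int_x^\infty\phi_+^{-2},\qquad
 \Psi=\begin{pmatrix}\phi_+&\phi_-\\ e^x&-e^{-x}\end{pmatrix}.
\]
Then $\phi_+'\phi_--\phi_+\phi_-'=2$, and $\Psi''=V_0\Psi$ with $V_0=\diag\big((1+\cos x)^2-\sin x,\ 1\big)$. The function $\chi=-\det\Psi=\phi_+e^{-x}+\phi_-e^x$ is positive and periodic. It is nonconstant if $s$ is large. The columns of $\Psi$ have Floquet multipliers $e^{\pm2\pi}$, so $\Phi=\Psi'\Psi^{-1}$ is periodic. A computation gives $\Phi_{12}=\Phi_{21}=2/\chi$.

Define $V=V_0-2\Phi'$. Since $V_0=\Phi'+\Phi^2$,
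\[
 -\partial_x^2+V_0=(-\partial_x-\Phi)(\partial_x-\Phi),\qquad-\partial_x^2+V=(\partial_x-\Phi)(-\partial_x-\Phi).
\]
The two operators therefore have the same Floquet multipliers at every nonzero energy, and by continuity at zero as well. By separation of variables, $-\Delta+V$ and $-\Delta+V_0$ have the same Fermi surfaces. The mean of $V_0$ is $\diag(3/2,1)$, so these surfaces are reducible by Theorem~\ref{thm:bilayer}(2).

The potential $V$ has the same mean as $V_0$. A constant matrix that commutes with all values of $V$ commutes with this mean and is therefore diagonal. It is scalar because $V_{12}=-4(1/\chi)'$ does not vanish identically.
\end{proof}

\end{document}
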